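# Edixhoven's jumps are rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the jumps of Edixhoven's filtration are rational for every semiabelian variety over a discretely valued field, with no restriction on the ramification or the residue field. For algebraically closed residue fields we prove that the motivic zeta function and the Néron component series are rational, and we determine the pole of the zeta function and its order. The main tool is a Néron smoothening with rational weights, which treats all tame extensions at once.

## 1. Introduction

Let $K$ be a complete discretely valued field with valuation ring $R$, uniformizer $\pi$, and valuation $v$ with $v(\pi)=1$. Assume that the residue field $k$ is separably closed of characteristic $p>0$. For the study of jumps this is no restriction: Néron models commute with strict henselization and completion, and residue characteristic $0$ is covered by the known tame case.

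Let $\mathbb N'$ be the set of positive integers prime to $p$. For $d\in\mathbb N'$ put $K(d)=K(\pi^{1/d})$, using compatible roots, and let $R(d)$ be its valuation ring. Let $G$ be a semiabelian $K$-variety of dimension $g$, and let $\mathcal G(d)$ be the Néron lft-model of $G_{K(d)}$. Write
$$\operatorname{coker}\big(\operatorname{Lie}\mathcal G(1)\otimes R(d)\to \operatorname{Lie}\mathcal G(d)\big)\cong\bigoplus_{i=1}^g R(d)/(\pi^{j_i(d)/d}),\qquad j_1(d)\le\dots\le j_g(d).$$
Edixhoven [Ed] defined a filtration of $\mathcal G(1)_k$ indexed by $\mathbb Z_{(p)}\cap[0,1]$. Its *jumps* are the real numbers $j_i=\lim j_i(d)/d$, the limit being taken over $\mathbb N'$ ordered by divisibility [HN3, §6.1]. Their sum is the *tame base change conductor* $c_{\rm tame}(G)$. Edixhoven asked in 1992 whether the jumps are rational ([Ed, 5.4.5]; see also [HN3, Question 10.1.2]).

Suppose $k$ is algebraically closed. Let $\Phi(d)$ be the component group of $\mathcal G(d)_k$, and put $\phi(d)=|\Phi(d)_{\rm tors}|$ and $\operatorname{ord}(d)=\sum_i j_i(d)$. Halle and Nicaise defined the *motivic zeta function* and the *component series*
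$$Z_G(T)=\sum_{d\in\mathbb N'}\phi(d)\,[\mathcal G(d)^0_k]\,\mathbb L^{\operatorname{ord}(d)}T^d\in K_0(\mathrm{Var}_k)[[T]],\qquad S_G(T)=\sum_{d\in\mathbb N'}\phi(d)T^d .$$
For an abelian variety, the coefficients of $\mathbb L^{-g}Z_G$ are the Loeser–Sebag motivic integrals [LS] of a Néron differential over the fields $K(d)$. The rationality of both series in the wildly ramified case is left open in [HN3].

### Previous results

The jumps were known to be rational for:

- tamely ramified semiabelian varieties [Ed, HN2];
- Jacobians of curves of index one [Ha, HN3, EHN], and related Prym varieties and semiabelian Jacobians [HN3, Ov];
- unirational groups, including tori, and abelian varieties with potentially totally multiplicative reduction, by work of Overkamp and Vanni from 2026 [OV].

The last two items assume $k$ algebraically closed, apart from special tori treated in [OV]. Rationality of $Z_G$ was known for tamely ramified $G$, for Jacobians and some related groups, and for the groups in the third item [HN2, HN3, Ov, OV]. Rationality of $S_G$ was known when the abelian part of $G$ is tame, a Jacobian, or potentially multiplicative [HN1, HN3]. For general abelian varieties, even those with potentially good reduction, the rationality of $c_{\rm tame}$ was unknown.

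### New results

**Theorem A.** *Let $G$ be any semiabelian $K$-variety. There are rational numbers $0\le j_1\le\dots\le j_g<1$ and formal coordinates $x_1,\dots,x_g$ at the identity of $G$, defined over $K$, such that for every $d\in\mathbb N'$ the completion of $\mathcal G(d)$ along the unit section is*
$$\operatorname{Spf}R(d)[[\pi^{\lfloor dj_1\rfloor/d}x_1,\dots,\pi^{\lfloor dj_g\rfloor/d}x_g]].$$
*In particular $j_i(d)=\lfloor dj_i\rfloor$ for all $d\in\mathbb N'$, and the jumps of $G$ are the rational numbers $j_i$.*

Let $A$ be the abelian quotient of $G$. Let $t(d)$ be the toric rank of the reduction of $A_{K(d)}$, and put $t_{\rm tame}=\max_d t(d)$.

**Theorem B.** *Assume $k$ algebraically closed. There is $e\in\mathbb N'$ such that for all $d\in\mathbb N'$, with $d_0=\gcd(d,e)$,*
$$t(d)=t(d_0),\qquad [\mathcal G(d)^0_k]=[\mathcal G(d_0)^0_k],\qquad \phi(d)=(d/d_0)^{t(d_0)}\phi(d_0).$$

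**Theorem C.** *Assume $k$ algebraically closed. Then $Z_G(T)$ is rational, and $Z_G(\mathbb L^{-s})$ has a unique pole, at $s=c:=c_{\rm tame}(G)$, of order $t_{\rm tame}+1$. Precisely:*

1. *For some $m\ge1$ with $mc\in\mathbb Z$, the series $(1-\mathbb L^{mc}T^m)^{t_{\rm tame}+1}Z_G(T)$ is a polynomial.*
2. *Any product of factors $1-\mathbb L^aT^b$ whose product with $Z_G$ is a polynomial contains at least $t_{\rm tame}+1$ factors with $a/b=c$.*

*The series $S_G(T)$ is rational, with a pole of order $t_{\rm tame}+1$ at $T=1$.*

The proofs give no explicit bound for $e$ or for the denominators of the jumps.

### Method

Néron smoothening, which also underlies the weak Néron models used by Loeser and Sebag [LS] to compute motivic invariants, terminates because a discrete defect decreases. Over $K(d)$ the number of steps can grow with $d$, so the process gives no control of the limit.

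We construct one smoothening for all $d$. It shrinks the coordinates of a formal group at speeds of the form $p^{-n}$ or $0$, and the speeds can change only finitely often. This shows that kernels exist in a category of formal groups with rational radii (Theorem 2.1). We then apply this to the Galois action on a semistable model.

Several ingredients are adapted from elsewhere. Graded reduction is due to Temkin [Te]. Our lexicographic invariant is modelled on the one used for weighted blowing up in [ATW]. Anisotropic additive forms are familiar from Tits's theory of unipotent groups and from van den Dries–Kuhlmann [DK]. The use of Weil restriction and of Galois eigen-coordinates follows [BLR] and [Ed].

## 2. Weighted formal groups

For $w\in\mathbb Q^n$ and a power series $h=\sum b_Ix^I$ over a finite extension of $K$, put
$$v_w(h)=\inf_I\,(v(b_I)+I\cdot w).$$
The numbers $v(b_I)+I\cdot w$ with $b_I\ne0$ lie in a discrete subgroup of $\mathbb Q$. The series with $v_w>-\infty$ form a complete valued ring.

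Define a category of *polydiscs* $D(w)$, for $w\in\mathbb Q^n$ and $n\geq 0$. A morphism $D(w)\to D(z)$ is a tuple of series $f_j\in K[[x_1,\dots,x_n]]$ **without constant term** such that $v_w(f_j)\ge z_j$. Composition is substitution, and products are given by concatenating weights. A *weighted formal group* is a commutative group object in this category. We write its law as $*$.

We use two kinds of *points* of $D=D(w)$:

- the elements of $D(P)=\operatorname{Hom}(P,D)$, for a polydisc $P=D(\omega)$, whose coordinates are valued by $v=v_\omega$;
- the elements of $D[d]=\{x\in K(d)^n: v(x_i)>w_i\text{ for all }i\}$, for $d\in\mathbb N'$.

Both constructions are functorial in $D$ and preserve products. For two points in the same set put $\delta(x,x')=\min_i(v(x_i-x_i')-w_i)$. Morphisms do not decrease $\delta$, and $D(P)$ is complete for $\delta$.

**Theorem 2.1.** *Let $f:D\to E$ be a homomorphism of weighted formal groups.*

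*(a) There is a homomorphism of weighted formal groups $N\to D$ that identifies $N(P)$ with $\ker(D(P)\to E(P))$ for every polydisc $P$.*

*(b) If $k$ is algebraically closed, then $N[d]$ is a subgroup of $\ker(D[d]\to E[d])$ whose index is bounded independently of $d$.*

The proof uses graded reduction. Let $\kappa=k[\tau^{\pm1}]$ be the graded ring of $K$, where $\tau$ is the class of $\pi$ and has degree $1$. The graded ring of $K(d)$ is $\kappa[\tau^{1/d}]$. For a power $q$ of $p$, let $\kappa^{(q)}$ be the subring of $q$-th powers. Nonzero homogeneous elements of these rings are invertible. Hence their $\mathbb Q$-graded modules have homogeneous bases, and graded submodules have graded complements.

Give $x_i$ degree $w_i$. A series in $\kappa[[x]]$ is *homogeneous* of degree $s$ if all its terms have degree $s$. A series $h\in K[[x]]$ with $v_w(h)\ge s$ has an initial form $\operatorname{in}_s h$, homogeneous of degree $s$, which vanishes if and only if $v_w(h)>s$.

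A morphism $f:D(w)\to D(z)$ has the *reduction* $\tilde f=(\operatorname{in}_{z_j}f_j)_j$. This is a *homogeneous map*: its components have no constant terms, and each has the degree of the corresponding target variable. Reduction respects composition, and every homogeneous map lifts. By Cramer's rule and the recursion of the formal inverse function theorem, $f$ is an isomorphism if the linear part of $\tilde f$ is invertible over $\kappa$. So homogeneous changes of coordinates lift to isomorphisms of polydiscs.

## 3. Homogeneous homomorphisms

In this section, formal groups and maps are over $\kappa$ and are homogeneous. The *order* $\operatorname{ord}$ of a series is its ordinary order of vanishing in the variables. The order of a tuple is the least order of its entries.

An *exponent sequence* is a sequence $a=(a_1\le\dots\le a_n)$ with entries in $\{1,p,p^2,\dots\}\cup\{\infty\}$. Given $a$, let $r$ be the number of finite entries, and put $u_i=1/a_i$, with $1/\infty=0$. The *slope* of the monomial $x^I$ is $I\cdot u$.

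Consider a homogeneous map of the form
$$Q=\sum_{i\le r}c_ix_i^{a_i},\qquad c_i\in V:=\kappa^m.$$
Call $Q$ *anisotropic* if it has no nontrivial zero in $\kappa^r$. We record three facts.

**(F1)** *If $Q$ has a nontrivial zero, it has one, $\lambda$, whose entries are homogeneous and for which $a_i(\deg\lambda_i-\deg x_i)$ is the same for all $i$ with $\lambda_i\neq0$.* This follows from the additivity of $Q$ by separating degrees.

**(F2)** *An anisotropic $Q$ has no nontrivial zero in $\kappa[[Y_1,\dots,Y_l]]$, or in $\kappa[\tau^{1/d}]$ for $d\in\mathbb N'$.*

In the first case, take the coefficient of the least monomial, for a graded monomial order, that occurs in some $\lambda_i^{a_i}$. In the second case let $q=a_r$. Since $q/a_i$ is prime to $d$, we can write $\lambda_i=\sum_{b=0}^{d-1}\lambda_{ib}\tau^{bq/(a_id)}$ with $\lambda_{ib}\in\kappa$. Then $Q(\lambda)=\sum_b\tau^{bq/d}Q(\lambda_{1b},\dots,\lambda_{rb})$, and the $\tau^{bq/d}$ are linearly independent over $\kappa$.

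We say that coordinates are *normal for $h$, with exponents $a$,* if
$$h=Q+(\text{terms of slope}>1),\qquad Q\text{ anisotropic}.$$

**(F3)** *In normal coordinates, for series $g_i\in\kappa[[Y]]$ without constant term, $\operatorname{ord}h(g_1,\dots,g_n)=\min_{i\le r}a_i\operatorname{ord}g_i$.*

Let $\mu$ be this minimum. If $\mu=\infty$ then $h(g)=0$. Otherwise the terms of slope $>1$ have order $>\mu$, and $Q(g)$ has order $\mu$ by (F2).

Now let $h$ be a homomorphism of formal groups whose source has dimension $n$. A *curve* is a homogeneous map $\gamma(\theta)$ into the source, where the single variable $\theta$ may have any rational degree. For $M\ge1$ let $F_M\subset\kappa^n$ be the graded submodule spanned by the tangent vectors $\gamma'(0)$ of curves with $\operatorname{ord}(h\circ\gamma)\ge M$. Every homogeneous element of $F_M$ is itself such a tangent vector, as one sees from products $\gamma_1(\lambda_1\theta)*\gamma_2(\lambda_2\theta)*\cdots$.

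Define the *type* of $h$ to be the nondecreasing sequence $a(h)$ in $\{1,2,\dots,\infty\}$ such that
$$\operatorname{rank}F_M=\#\{i:a_i(h)\ge M\}\quad\text{for all }M.$$

**Lemma 3.1.** *The type $a(h)$ is an exponent sequence, and there are normal coordinates for $h$ with exponents $a(h)$.*

*Proof.* Put $a=a(h)$. Choose a homogeneous basis $\xi_1,\dots,\xi_n$ such that each $F_M$ is spanned by the $\xi_i$ with $a_i\ge M$. Let $\rho_i$ be the degree of the parameter of a curve with tangent vector $\xi_i$, and let $x_i$ be a new variable of degree $\rho_i$. For $i\le r$ choose a curve $\gamma_i$ with tangent vector $\xi_i$ and
$$h(\gamma_i(\theta))=c_i\theta^{a_i}+O(\theta^{a_i+1}).$$

Suppose a finite $a_i$ is not a power of $p$. Choose $\zeta\in k$ with $\zeta\ne1$ and $\zeta^{a_i}=1$. Along $\gamma_i(\theta)*\gamma_i(\zeta\theta)^{-1}$ the map $h$ has order $>a_i$. But the tangent vector $(1-\zeta)\xi_i$ is not in $F_{a_i+1}$, a contradiction.

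Next suppose that $Q=\sum c_ix_i^{a_i}$ has a nontrivial zero $\lambda$, chosen as in (F1). Let $q$ be the largest $a_i$ with $\lambda_i\neq0$. By (F1), the product of the $\gamma_i(\lambda_i\theta^{q/a_i})$ with $\lambda_i\ne0$ is homogeneous for a suitable degree of $\theta$. Along it $h$ has order $>q$. Its tangent vector $\sum_{a_i=q}\lambda_i\xi_i$ is not in $F_{q+1}$, again a contradiction. So $Q$ is anisotropic.

Put $x'=(x_1,\dots,x_r)$, $x''=(x_{r+1},\dots,x_n)$ and $\beta(x')=\gamma_1(x_1)*\dots*\gamma_r(x_r)$. Since $h$ is a homomorphism, $h\circ\beta=Q+(\text{terms of slope}>1)$.

For each $M$, a product of curves gives a map $\varphi_M(x'')$ with linear part $\sum_{i>r}\xi_ix_i$ and $\operatorname{ord}(h\circ\varphi_M)\ge M$. The map $\beta(x')*\varphi_M(x'')$ is invertible, so
$$\varphi_{M+1}=\beta(g')*\varphi_M(g'')$$
for tuples $g',g''$ of series in $x''$, where $g''$ has linear part $x''$. Inductively reparametrize $\varphi_{M+1}$ so that $g''=x''$. Then $h(\beta(g'))$ has order $\ge M$, so $\operatorname{ord}g'_i\ge M/a_i$ by (F3).

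Hence the $\varphi_M$ converge $x''$-adically to a map $\varphi$ with the same linear part and with $h\circ\varphi=0$. The invertible map $\beta(x')*\varphi(x'')$ gives normal coordinates. ∎

The next lemma is what makes the smoothening stabilize.

**Lemma 3.2.** *Let $h$ be a homomorphism to an additive formal group. Suppose that, for some exponent sequence $a$,*
$$h=\sum_{i\le r}c_ix_i^{a_i}+(\text{terms of slope}<1),$$
*where the first sum is anisotropic. Then at least one of the following holds.*

*(i) $a(h)<a$ in the lexicographic order.*

*(ii) $h=\sum_{i\le r}c'_iy_i^{a_i}$, this form is anisotropic, and*
$$y_i=x_i+(\text{a series in the }x_j\text{ with }a_j>a_i).$$
*Each $y_i$ is homogeneous of the same degree as $x_i$, has no constant term, and has only terms of slope $\le 1/a_i$.*

*Proof.* We first note:

$(\dagger)$ A homomorphism to an additive group that is a series in $x_1^q,\dots,x_n^q$ and has order $>q$ is a series in $x_1^{pq},\dots,x_n^{pq}$.

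Indeed, write it as $H(x_1^q,\dots,x_n^q)$. Then $H(m(X,Y))=H(X)+H(Y)$, where $m$ is the group law with its coefficients raised to the $q$-th power. Differentiating in $Y$ at $Y=0$ gives $dH(X)\cdot\partial_Ym(X,0)=dH(0)=0$. The matrix $\partial_Ym(X,0)$ is invertible, so $dH=0$, which proves $(\dagger)$.

Grade $V=\kappa^m$ so that the coefficient of $x^I$ in $h$ has degree $-\deg x^I$. We run through $q=1,p,p^2,\dots$. At the start of stage $q$ we have
$$V=\bigoplus_{a_i<q}\kappa^{(a_i)}c_i'\ \oplus\ V_q,\qquad h=\sum_{a_i<q}c_i'y_i^{a_i}+h_q,$$
with the following properties:

- the first sum is a direct sum of additive groups, the $c'_i$ are nonzero, and $V_q$ is a graded $\kappa^{(q)}$-module;
- $h_q$ is a homomorphism, and it is a series in the $x_j^q$ with coefficients in $V_q$;
- $h_q=\sum_{q\le a_i<\infty}c_{i,q}x_i^{a_i}+(\text{terms of slope}<1)$, where the first sum is anisotropic.

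We begin with $V_1=V$ and $h_1=h$.

At stage $q$, put $c_i'=c_{i,q}$ for those $i$ with $a_i=q$. By anisotropy these vectors are independent over $\kappa^{(q)}$. Let $V_{pq}$ be a graded $\kappa^{(q)}$-complement to their span in $V_q$. A monomial in the $x_j^q$ of slope $<1$ involves only variables with $a_j>q$. Projecting coefficients therefore gives
$$h_q=\sum_{a_i=q}c_i'y_i^q+h_{pq},$$
where the $y_i$ have the shape required in (ii), and $h_{pq}$ is a series in the $x_j^q$ with $a_j>q$, with coefficients in $V_{pq}$.

The projection is $\kappa^{(q)}$-linear, so it commutes with substitution into series in the $x_j^q$. Hence $h_{pq}$ is a homomorphism. Its part of slope $1$ is anisotropic: a nontrivial zero could be completed to a nontrivial zero of the corresponding part of $h_q$, by choosing the entries with $a_i=q$.

If $h_{pq}$ has order $>q$, then $(\dagger)$ lets us pass to stage $pq$. Suppose this happens at every stage. Once $q$ exceeds all finite $a_i$, the series $h_q$ no longer changes, and its order is unbounded. So it is zero. This gives (ii), anisotropy following from the direct sum.

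Otherwise, at some stage $h_{pq}$ has a nonzero part $\sum_{a_j>q}b_jx_j^q$ of order $q$. Use as coordinates the $y_i$ with $a_i\le q$ and the $x_j$ with $a_j>q$. For a curve $\gamma$, the summands of
$$h(\gamma)=\sum_{a_i\le q}c_i'y_i(\gamma)^{a_i}+h_{pq}(\gamma)$$
have their coefficients in different direct summands of $V$. So the order of $h(\gamma)$ is the minimum of their orders.

For $M\le q$, it follows that $F_M$ is spanned by the coordinate directions with $a_i\ge M$. Moreover $F_{q+1}$ lies in the span of the directions with $a_j>q$, and within it in the proper graded submodule defined by $\sum b_j\xi_j^q=0$. Thus $a(h)$ and $a$ have the same number of entries equal to $M$ for each $M<q$, and $a(h)$ has more entries equal to $q$. This is (i). ∎

## 4. Weighted smoothening: proof of Theorem 2.1

Write $E=D(z)$, and for a vector $y$ put $\nu(y)=\min_j(v(y_j)-z_j)$. For rational $s\ge0$, the polydisc $E_s=D(z_1+s,\dots,z_m+s)$ is a subgroup of $E$. For $s>0$ its reduction is additive, because on $E_s$ the nonlinear terms of the group law have $\nu\ge2s$. Define subgroup functors
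$$H_s(P)=\{x\in D(P):\nu(f(x))\ge s\}.$$
Then $H_0=D$, and the intersection of the $H_s$ is the kernel of $f$.

### One step

Suppose that $H_s$ is represented by a polydisc $D(w)$. By Yoneda's lemma $D(w)$ is a weighted formal group, and $f:D(w)\to E_s$ is a homomorphism. Suppose that the coordinates are normal for its reduction $\tilde f$, with exponents $a$ and form $Q$. Lemma 3.1 allows us to arrange this.

Write $f=\sum b_Ix^I$ and put
$$g_I=\nu(b_I)+I\cdot w-s\ \ge 0.$$
By normality, $g_I>0$ for every monomial of slope $\le1$ other than the $x_i^{a_i}$. Set
$$\varepsilon=\min\Big(\{1\}\cup\Big\{\frac{g_I}{1-I\cdot u}:I\cdot u<1\Big\}\Big),\qquad s'=s+\varepsilon,\qquad w'=w+\varepsilon u. \tag{1}$$
The finite $g_I$ lie in a discrete subgroup of $\mathbb Q$, and there are only finitely many slopes $<1$. So the minimum exists and is a positive rational number.

**Claim.** *For a point $x$ of $D(w)$, of either kind,*
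$$\nu(f(x))\ge s'\iff v(x_i)\ge w_i'\ \text{ for all } i\le r. \tag{2}$$

Put $\eta=\min_{i\le r}a_i(v(x_i)-w_i)\in[0,\infty]$. The right side of (2) says that $\eta\ge\varepsilon$.

- If $\eta\ge\varepsilon$, every term satisfies $\nu(b_Ix^I)\ge s+g_I+\varepsilon I\cdot u\ge s'$.
- If $0<\eta<\varepsilon$, every term other than those in the $x_i^{a_i}$ satisfies $\nu(b_Ix^I)\ge s+g_I+\eta I\cdot u>s+\eta$. So the initial form of $f(x)$ at level $s+\eta$ is $Q$ evaluated at the $\operatorname{in}_{w_i+\eta u_i}x_i$. This is nonzero by (F2), so $\nu(f(x))=s+\eta<s'$.
- If $\eta=0$, then $x\in D(w)(P)$ for some $P$. The initial form of $f(x)$ at level $s$ is $\tilde f(\tilde x)$, which is nonzero by (F3). So $\nu(f(x))=s<s'$.

This proves the claim.

Thus $D(w')$ represents $H_{s'}$. Its group law is given by the same series as that of $D(w)$. Passing from $(w,s)$ to $(w',s')$ replaces $g_I$ by $g_I+\varepsilon(I\cdot u-1)$. Hence the reduction of $f:D(w')\to E_{s'}$ is
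$$h=Q+(\text{terms of slope}<1). \tag{3}$$
Since $s'>0$, Lemma 3.2 applies to $h$.

If (ii) holds, we lift $y_1,\dots,y_r$ and keep $x_{r+1},\dots,x_n$. This gives normal coordinates with the same weights $w'$ and the same exponents $a$, and we call the step *stationary*. Otherwise (i) holds, and Lemma 3.1 gives normal coordinates with lexicographically smaller exponents.

### Proof of (a)

Iterating gives numbers $0=s_0<s_1<\cdots$ and weighted formal groups $D=D_0\supset D_1\supset\cdots$, with $D_l$ representing $H_{s_l}$. The maps $D_{l+1}\to D_l$ are injective on both kinds of points.

Exponent sequences of length $n$ are well ordered lexicographically. So all steps from some index $l_0$ on are stationary. For $l\ge l_0$ the exponents $a$ are constant, and the weights of $D_l$ are $\alpha+s_lu$ for a fixed $\alpha\in\mathbb Q^n$.

By (1), for $l\ge l_0$ either $s_{l+1}=s_l+1$, or
$$s_{l+1}=\frac{\nu(b_I)+I\cdot\alpha}{1-I\cdot u}$$
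for some $I$ of slope $<1$, where $b_I$ is a coefficient of $f$ on $D_l$. All numbers of this last form lie in one discrete subgroup of $\mathbb Q$, which depends only on $z$, $\alpha$ and $a$. Hence $s_l\to\infty$, and the kernel of $f$ on $D(P)$ is $\bigcap_lD_l(P)$.

Put $N=D(\alpha_{r+1},\dots,\alpha_n)$, and let $\mathrm{pr}:D_{l_0}\to N$ be the coordinate projection. Stationary steps keep the last $n-r$ coordinates. So $\mathrm{pr}$ restricts to the coordinate projection on each $D_l$ with $l\ge l_0$.

Suppose $r>0$. For two points with the same image under $\mathrm{pr}$, the inclusion $D(w')\subset D(w)$ increases $\delta$ by at least $\varepsilon/a_r$, and changes of coordinates preserve $\delta$. Thus two points of $D_l$ with the same image satisfy
$$\delta\ge (s_l-s_{l_0})/a_r\quad\text{in }D_{l_0}. \tag{4}$$
If $r=0$, two such points are equal.

The fibres of $D_l(P)\to N(P)$ over a given point are therefore nested nonempty closed subsets of the complete space $D_{l_0}(P)$, with diameters tending to zero. So $\mathrm{pr}:\bigcap_lD_l(P)\to N(P)$ is bijective, naturally in $P$. This proves (a).

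The resulting morphism $N\to D$ factors through each $D_l$, for $l\ge l_0$, as a section of $\mathrm{pr}$. Together with (4) this gives
$$N[d]=\bigcap_lD_l[d]. \tag{5}$$

### Proof of (b)

Let $C_l$ be the kernel of $f$ on $D_l[d]$. By (5), it suffices to bound each index $[C_l:C_{l+1}]$ independently of $d$, and to show that it is $1$ for stationary steps. We use the notation of one step, with $D_l=D(w)$.

Let $x\in C_l$. By (2), $v(x_i)\ge w_i'$ for $i\le r$, while $v(x_i)>w_i=w_i'$ for $i>r$. Put $\bar x=(\operatorname{in}_{w_i'}x_i)_{i\le r}$. Then $h(\bar x,0)=0$, with $h$ as in (3).

Suppose $x,y\in C_l$ and $\bar x=\bar y$. Then $x^{-1}*y\in C_{l+1}$. Indeed, the series $X^{-1}*(X+U)$ defines a morphism for both $w$ and $w'$, and it vanishes at $U=0$. It converges at $(x,y-x)$, and there every term of its $i$-th component has valuation $>w_i'$. So it suffices to count the possible $\bar x$.

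We have $\bar x_i=0$ unless $w_i'\in\mathbb Z_{(p)}$, and in that case $\bar x_i=\lambda_i\tau^{w_i'}$ with $\lambda_i\in k$. The equation $h(\bar x,0)=0$ is a system of polynomial equations over $k$ in these $\lambda_i$, and the system does not depend on $d$. All its terms have slope $\le1$. By (F2), the parts of slope $1$ have no nontrivial common zero in $k$. As $k$ is algebraically closed, they generate an ideal of finite colength. Hence so does the system, and it has finitely many solutions.

For a stationary step, $h=\sum c_i'y_i^{a_i}$. By (F2), $y_i(\bar x,0)=0$ for all $i\le r$. The triangular shape of the $y_i$ then gives $\bar x=0$. ∎

## 5. Proof of Theorem A

Choose a finite Galois extension $L/K$, with group $\Gamma$, over which the toric part of $G$ splits and $A$ has semistable reduction. We use the following standard facts ([SGA7, VIII–IX], [BLR, §§7.4, 10.1]). The identity component $\mathcal B$ of the Néron lft-model of $G_L$ is a semiabelian $\mathcal O_L$-scheme. It is an extension of the corresponding scheme for $A_L$ by a split torus. Its formation commutes with finite separable extensions of $L$. By the Néron property, $\Gamma$ acts semilinearly on $\mathcal B$.

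Let $y_1,\dots,y_g$ be formal coordinates along the unit section of $\mathcal B$. Let $P=D(\omega)$ be a polydisc with variables $X$. For a field $M\supset K$, write $\hat G(M[[X]])$ for the group of points of $G(M[[X]])$ that equal the identity at $X=0$. Put
$$W(P)=\{\varphi\in\hat G(L[[X]]):v_\omega(y_j(\varphi))\ge0\text{ for all }j\}.$$
This is a $\Gamma$-stable subgroup, because the group law and the semilinear action are given by series over $\mathcal O_L$.

Since $K$ is complete and discretely valued, $L$ has a $K$-basis $(e_b)$ such that $v(\sum \lambda_be_b)=\min_b v(\lambda_be_b)$ for all $\lambda_b\in K$. Writing $y_j=\sum_by_{jb}e_b$ shows that $W$ is represented by a polydisc, in which $y_{jb}$ has weight $-v(e_b)$. So $W$ is a weighted formal group.

Apply Theorem 2.1 to
$$f:W\to\prod_{\sigma\in\Gamma}W,\qquad\varphi\mapsto(\sigma(\varphi)*\varphi^{-1})_\sigma .$$
We obtain $N=D(w)$, with $w$ rational, such that
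$$N(P)=W(P)^\Gamma=W(P)\cap\hat G(K[[X]]).$$

**Lemma 5.1.** *Suppose that all $\omega_i$ lie in $\frac1d\mathbb Z$. Put $Z_i=\pi^{-\omega_i}X_i$ and $S=R(d)[[Z]]$. A point $\varphi\in\hat G(K[[X]])$ lies in $N(P)$ if and only if its image in $G(K(d)[[X]])$ comes from $\mathcal G(d)(S)$.*

*Proof.* Let $M=L\cdot K(d)$. The series over $M$ with $v_\omega\ge0$ form the ring $\mathcal O_M[[Z]]=S\otimes_{R(d)}\mathcal O_M$.

Suppose $\varphi$ comes from $\mathcal G(d)(S)$. At $Z=0$ this point is the unit section. Since $S$ is local, the point factors through $\mathcal G(d)^0$. The base change morphism $\mathcal G(d)^0\otimes\mathcal O_M\to\mathcal B\otimes\mathcal O_M$ shows that $y_j(\varphi)\in\mathcal O_M[[Z]]$. So $\varphi\in N(P)$.

Conversely, let $\varphi\in N(P)$. The series $y_j(\varphi)$ define a point of $\mathcal B(\mathcal O_M[[Z]])$, hence a point of $G(S[1/\pi]\otimes_{K(d)}M)$. This ring injects into $M[[Z]]$, where the point becomes $\varphi$. As $G$ is separated, the point is invariant under $\operatorname{Gal}(M/K(d))$. So it descends to $G(S[1/\pi])$.

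The ring $R(d)$ is excellent, so $R(d)\to S$ is regular. By Popescu's theorem [St, Tag 07GC], $S$ is a filtered colimit of smooth $R(d)$-algebras $S_\lambda$. Our point comes from some $G(S_\lambda[1/\pi])$, which equals $\mathcal G(d)(S_\lambda)$ by the Néron property. ∎

Fix $d\in\mathbb N'$. The group $\operatorname{Gal}(K(d)/K)=\mu_d$ acts $R$-linearly on the completed ring of $\mathcal G(d)$ along the unit section. Choose an eigenbasis of the cotangent space of $\mathcal G(d)_k$ at the identity. Since $d\in R^\times$ and $\mu_d\subset R$, it lifts to eigenvectors in the ideal of the unit section. These lifts are formal coordinates on $\mathcal G(d)$. They have the form $\pi^{-z_i}\xi_i$, where $z_i\in\frac1d\mathbb Z$ and the $\xi_i$ are invariant. Thus the $\xi_i$ are formal coordinates on $G$ over $K$.

Let $P$ be any polydisc with weights in $\frac1d\mathbb Z$. By Lemma 5.1, the coordinates $\xi$ identify $N(P)$ with $D(z)(P)$. On the other hand, the finite values of $v_\omega$ on $K[[X]]$ lie in $\frac1d\mathbb Z$, so
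$$N(P)=D(w)(P)=D(\lceil dw\rceil/d)(P).$$
Apply Yoneda's lemma in the full subcategory of polydiscs with weights in $\frac1d\mathbb Z$. It shows that the series expressing $\xi$ in the coordinates $x$ of $N$ form an isomorphism $D(\lceil dw\rceil/d)\to D(z)$.

In particular $N$ has dimension $g$, and $x_1,\dots,x_g$ are formal coordinates on $G$. They do not depend on $d$. An isomorphism of polydiscs preserves the valuations of series over $K(d)$, so
$$R(d)[[\pi^{-z_1}\xi_1,\dots,\pi^{-z_g}\xi_g]]=R(d)[[\pi^{-\lceil dw_1\rceil/d}x_1,\dots,\pi^{-\lceil dw_g\rceil/d}x_g]].$$
Rescale the $x_i$ by integral powers of $\pi$ so that $j_i:=-w_i$ lies in $[0,1)$, and reorder them. Then $-\lceil dw_i\rceil=\lfloor dj_i\rfloor$, which gives the stated description of the completion. Comparing it with the case $d=1$ gives $j_i(d)=\lfloor dj_i\rfloor$. ∎

## 6. Proof of Theorem B

From now on $k$ is algebraically closed. For a finite separable extension $M/K$, write $\mathcal G_M$ for the Néron lft-model of $G_M$. Its component group $\Phi_M$ is finitely generated.

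We use the following facts about a finite Galois extension $M'/M$ with group $\Delta$ ([BLR, 10.1/4], [Ed, §§4–5], [HN2, §4]). The Weil restriction of $\mathcal G_{M'}$ to $\mathcal O_M$ is the Néron lft-model of the Weil restriction of $G_{M'}$. Its special fibre is an extension of $(\mathcal G_{M'})_k$ by a smooth connected unipotent group. If $M'/M$ is tame, then $\mathcal G_M$ is its closed subscheme of $\Delta$-fixed points.

The inclusion and the norm extend to these models. They induce maps in both directions on component groups, and on the maximal semiabelian quotients of the identity components of the special fibres. The two composites are $|\Delta|$ and $\sum_{\sigma\in\Delta}\sigma$. In particular, for $d\mid d'$ in $\mathbb N'$,
$$\Phi(d)[p^\infty]=\Phi(d')[p^\infty]^{\operatorname{Gal}(K(d')/K(d))}. \tag{6}$$

The essential new point is the next proposition. The rest of the section uses standard arguments of the kind found in [HN1, HN3].

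**Proposition 6.1.** *The order of $\Phi(d)[p^\infty]$ is bounded independently of $d\in\mathbb N'$.*

*Proof.* By (6) we may replace $K$ by its maximal tame extension in $L$. Then $\Gamma$ is a $p$-group, and $L(d)=L\otimes_KK(d)$ is a field with Galois group $\Gamma$ over $K(d)$. Let $W$, $f$ and $N=D(w)$ be as in §5.

By the extension structure of $\mathcal B$ and Hilbert's Theorem 90, $\Phi_{L(d)}$ is an extension of the component group of $A_{L(d)}$ by that of the split toric part. On each of these two groups, the map induced by $L\subset L(d)$ has kernel and cokernel killed by a power of $d$. For $A$ this follows from the description by the monodromy pairing [SGA7, IX, §§10–11]. Hence $\Phi_{L(d)}[p^\infty]\cong\Phi_L[p^\infty]$.

It remains to bound
$$\Psi=\ker(\Phi(d)\to\Phi_{L(d)})=\mathcal B(\mathcal O_{L(d)})^\Gamma\big/\,\mathcal G(d)^0(R(d)).$$
This group is killed by $|\Gamma|$, so it is a $p$-group. Let $G^+$ be the kernel of the reduction map $\mathcal B(\mathcal O_{L(d)})^\Gamma\to\mathcal B(k)^\Gamma$, and let $\Psi^+$ be its image in $\Psi$.

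The norm maps $\mathcal B(\mathcal O_{L(d)})$ into $\mathcal G(d)^0(R(d))$, and $\mathcal B(\mathcal O_{L(d)})\to\mathcal B(k)$ is onto. So $\Psi/\Psi^+$ is a subquotient of
$$\mathcal B(k)^\Gamma\Big/\Big(\sum_{\sigma\in\Gamma}\sigma\Big)\mathcal B(k).$$
This group does not depend on $d$. It is finite, because it is killed by $|\Gamma|$ and the reduced identity component of $\mathcal B_k^\Gamma$ is semiabelian, hence divisible.

Now consider $\Psi^+$. The $v(e_b)$ represent the distinct classes of $|\Gamma|^{-1}\mathbb Z/\mathbb Z$, so they remain distinct modulo $\frac1d\mathbb Z$. Therefore $W[d]$ is the kernel of $\mathcal B(\mathcal O_{L(d)})\to\mathcal B(k)$, and $G^+$ is the kernel of $f$ on $W[d]$. By Theorem 2.1(b), the index $[G^+:N[d]]$ is bounded. It suffices to show that $N[d]$ maps to zero in $\Psi$.

Let $x\in N[d]$. Choose a multiple $d'\in\mathbb N'$ of $d$ so large that $v(x_i)>\lceil d'w_i\rceil/d'$ for all $i$. By §5, the values $x_i$ define a point of $\mathcal G(d')(R(d'))$ that reduces to the identity. Its image in $\mathcal B$ has coordinates $y_j(x)$, so it is the given point of $G^+$. The class of $x$ thus vanishes in $\Phi(d')$, and so its class in $\Phi(d)$ is killed by $d'/d$. As $\Psi$ is a $p$-group, this class is zero. ∎

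### The $p$-part of $\phi(d)$

Choose $e\in\mathbb N'$ for which $|\Phi(e)[p^\infty]|$ is maximal. By (6), $\Phi(de)[p^\infty]=\Phi(e)[p^\infty]$ for all $d\in\mathbb N'$. The image of $\operatorname{Gal}(K(de)/K(d))$ in $\operatorname{Gal}(K(e)/K)$ is $\operatorname{Gal}(K(e)/K(d_0))$, where $d_0=\gcd(d,e)$. Applying (6) again gives
$$\Phi(d)[p^\infty]=\Phi(d_0)[p^\infty].$$
This remains true when $e$ is replaced by a multiple in $\mathbb N'$.

### Identity components

Let $J(d)$ be the maximal semiabelian quotient of $\mathcal G(d)^0_k$. The kernel of the quotient map is split unipotent, so $[\mathcal G(d)^0_k]=\mathbb L^{g-\dim J(d)}[J(d)]$.

For $d\mid d'$, the kernel of $J(d)\to J(d')$ is unipotent, because $\mathcal G(d)$ is closed in the Weil restriction of $\mathcal G(d')$. It is also killed by $d'/d$, so it is trivial. The image lies in the fixed locus of $\operatorname{Gal}(K(d')/K(d))$ and contains the image of the norm. So $J(d)$ is the reduced identity component of this fixed locus.

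Replace $e$ by a multiple for which $\dim J(e)$ is maximal. Then $J(de)=J(e)$ for all $d$, and the argument just given shows that $J(d)\cong J(d_0)$.

### The prime-to-$p$ part of $\phi(d)$

Enlarge $e$ so that it is divisible by the prime-to-$p$ part of $|\Gamma|$. Fix a prime $\ell\ne p$, and put $V=V_\ell G$. Let $I_d$ and $I_L$ be the absolute Galois groups of $K(d)$ and $L$.

We have $V^{I_L}=V_\ell\mathcal B_k$, and hence
$$Y:=V/V^{I_L}\cong V_\ell A/(V_\ell A)^{I_L}.$$
By Grothendieck's orthogonality theorem [SGA7, IX, §2], $Y$ is dual to the rational Tate module of the maximal torus in the reduction of $A_L$. So the Galois group acts on both $V^{I_L}$ and $Y$ through $\Gamma$. The norm maps show that $t(d)$ is the dimension of the $I_d$-fixed part of this torus, that is, $t(d)=\dim Y^{I_d}$. Since $I_d$ and $I_{d_0}$ have the same image in $\Gamma$, we get $t(d)=t(d_0)$.

Let $\Lambda$ be the submodule of $T_\ell G$ fixed by wild inertia. Let $\sigma$ be a topological generator of tame inertia, and put $\Lambda_d=(\sigma^d-1)\Lambda$. The group $\mathcal G(d)^0(R(d))$ is $\ell$-divisible. So $\Phi(d)[\ell^\infty]$ is the quotient of
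$$G(K(d))[\ell^\infty]=(\Lambda\otimes\mathbb Q_\ell/\mathbb Z_\ell)^{\sigma^d}$$
by its maximal divisible subgroup. By the snake lemma,
$$\Phi(d)[\ell^\infty]\cong(\Lambda/\Lambda_d)_{\rm tors}. \tag{7}$$

The eigenvalues of $\sigma$ on $\Lambda$ are $e$-th roots of unity. Since $I_L$ acts unipotently on $V$, we have $V^{I_{d_0}}\subset V^{I_L}$. So the eigenvalue $1$ of $\sigma^{d_0}$ has multiplicity $\dim V^{I_{d_0}}+t(d_0)$ on $\Lambda$, and multiplicity $t(d_0)$ on $\Lambda_{d_0}$.

Put $n=d/d_0$. Then
$$\Lambda_d=(1+\sigma^{d_0}+\dots+\sigma^{(n-1)d_0})\Lambda_{d_0}.$$
An eigenvalue $\zeta\ne1$ of $\sigma^{d_0}$ has order dividing $e/d_0$, which is prime to $n$. So $1+\zeta+\dots+\zeta^{n-1}$ is a cyclotomic unit. Taking determinants, $[\Lambda_{d_0}:\Lambda_d]$ is the $\ell$-part of $n^{t(d_0)}$. By (7), this index is the $\ell$-part of $\phi(d)/\phi(d_0)$.

Combining all primes proves Theorem B. ∎

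## 7. Proof of Theorem C

Let $m$ be a common multiple of $p$, $e$ and the denominators of the $j_i$. By Theorem A, $\operatorname{ord}(d+m)=\operatorname{ord}(d)+mc$. By Theorem B, with $d_0=\gcd(d,e)$,
$$Z_G(T)=\sum_{\substack{1\le d<m\\ p\nmid d}}\phi(d_0)\,[\mathcal G(d_0)^0_k]\,\mathbb L^{\operatorname{ord}(d)}T^d\sum_{i\ge0}\Big(\frac{d+im}{d_0}\Big)^{t(d_0)}(\mathbb L^{mc}T^m)^i. \tag{8}$$
The coefficient in the inner sum is a polynomial in $i$ of degree $t(d_0)$ with integer coefficients. So the inner sum becomes a polynomial after multiplication by $(1-\mathbb L^{mc}T^m)^{t(d_0)+1}$. This proves assertion 1.

For assertion 2, use the virtual Poincaré polynomial [Ni, Appendix], normalized to be $\sum b_i(X)U^i$ for smooth proper $X$, and evaluate it at $U=2$. This is a ring homomorphism $K_0(\mathrm{Var}_k)\to\mathbb Z$. It sends $\mathbb L$ to $4$, $[\mathbb G_m]$ to $3$, and an abelian variety of dimension $b$ to $9^b$. By the Chevalley decomposition it is positive on every $[\mathcal G(d)_k^0]$.

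After this specialization, the summand of (8) indexed by $d$ has a pole of order $t(d_0)+1$ at $T=4^{-c}$. All summands are positive as $T$ increases to $4^{-c}$, so these poles cannot cancel. The value $t(d_0)=t_{\rm tame}$ occurs for $d=e$. The specialized series therefore has a pole of order exactly $t_{\rm tame}+1$. A factor $1-4^aT^b$ vanishes at $4^{-c}$ only if $a/b=c$, and then to order one. This proves assertion 2.

Replacing $\mathbb L$ and the classes $[\mathcal G(d_0)^0_k]$ by $1$ in (8) gives a formula for $S_G(T)$, and the same argument proves the last statement. ∎
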